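\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\LM}{\textnormal{\textsf{LM}}}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\myparagraph}[1]{\paragraph{#1.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\bf One EPR Pair Can Be Worth Exponentially Many Bits of Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In CCC 2023, Arunachalam and Girish gave a partial function whose two-way classical communication
complexity grows exponentially when the players' entanglement is cut from about $k^5\log^3 n$ qubits
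to $O(k)$ qubits. How small such a cut can be has remained open. We show that one qubit is enough:
there is a partial function that can be computed with $k$ EPR pairs and $O(k)$ bits of communication,
but that needs $2^{\Omega(k)}$ bits with any shared state of $k-1$ qubits per player.
\end{abstract}

\section{Introduction}

Two players, Alice and Bob, wish to compute a function of their separate inputs while exchanging few
bits. Resources shared before the inputs arrive can help them. For shared randomness the extent of this
help is well understood. A shared random bit is worth at most one bit of communication, since Alice can
toss it herself and send it, and logarithmically many shared bits always suffice~\cite{New91}. Shared
entanglement is more powerful. Combined with teleportation~\cite{BBC93}, Raz's separation between quantum
and classical communication~\cite{Raz99} gives a partial function for which $O(\log n)$ EPR pairs reduce the
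communication from $n^{\Omega(1)}$ bits to $O(\log n)$.

This paper concerns how abruptly such a saving can set in. It might accumulate gradually, with each EPR
pair reducing the communication by a modest factor. Or there might be a threshold below which entanglement
cannot be made up for by any reasonable amount of talking. The sharpest form of the question is the following.
\begin{quote}
\emph{Can the loss of a single EPR pair increase the two-way classical communication complexity of a
function exponentially?}
\end{quote}

Several earlier results show that a large loss can have this effect. Gavinsky~\cite{Gav08} and Jain,
Klauck, and Nayak~\cite{JKN08} gave relational problems that are easy with $\Theta(k\log n)$ EPR pairs and
hard for \emph{one-way} protocols with $O(k)$ qubits of entanglement. Arunachalam and Girish~\cite{AG23}
obtained a similar one-way separation for a partial function. They also answered a question of Gavinsky by treating
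\emph{two-way} protocols, and theirs is the finest two-way separation we know of. Their function is easy
with $\tilde\Theta(k^5\log^3n)$ EPR pairs and needs $\Omega(n^{1/4})$ bits with $O(k)$ qubits of entanglement.
All these proofs multiply an estimate for unentangled protocols by a power of the dimension of the shared
state. We explain in Section~\ref{sec:sketch} why an argument of this kind cannot detect a single pair.

Sharp bounds on entanglement are known for other kinds of tasks. Teleporting an $n$-dimensional system
with a state of Schmidt number $d$ has entanglement fidelity at most $d/n$~\cite{TH00}, and there are
near-optimal bounds for remote state preparation~\cite{BHL05,KL26}. There, however, the output is a quantum
state, whereas we ask for one classical bit. Dimension witnesses~\cite{BPA08} have classical outputs, but
they forbid communication.

We answer the question positively, using a function that we call the \emph{Labelled Measurement Problem}
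($\LM$). Alice holds a vector $u\in\pmo^n$, viewed as a quantum state. Bob holds vectors
$g_1,\ldots,g_L\in\pmo^n$, which describe a measurement with $L$ outcomes. Alice also holds a label
$x_\ell\in\pmo$ for each outcome $\ell$. They are promised that the expected label of the outcome is roughly
at least $\theta$ or roughly at most $-\theta$, and must decide which. With $\log_2 n$ EPR pairs this is easy:
Alice teleports her state, Bob measures it and reports the outcome, and Alice announces its label.
The \emph{advantage} of this protocol, that is, the probability of a correct answer minus that of a wrong one,
is at least $\theta-o(1)$.

Our main result, Theorem~\ref{thm:main}, is that for every $d\le n$ the best advantage obtainable from a state
of Schmidt number $d$ is
$$ \theta\cdot\frac dn\pm o(1), $$
and that this stays so for every amount of two-way communication from $O(\log n)$ up to $o(n^{1/10})$ bits.
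Each lost EPR pair therefore halves the advantage, and communication does not restore it. Taking $n=2^k$ and
$\theta=1/2$ gives a function that has error $1/4+o(1)$ with $k$ EPR pairs and $6k+2$ bits, while error $1/3$
with $k-1$ qubits of entanglement requires $\Omega(2^{k/10})$ bits. The same holds for the number of qubits
sent in protocols that mix quantum and classical messages. We also obtain a nonlocal game that obeys the same
law (Theorem~\ref{thm:game}). It is played without communication, and its value certifies the Schmidt number
of the players' state even if they secretly exchange exponentially more bits than they have qubits.

The proof rests on a sampling theorem for functions whose values are positive semidefinite matrices. Its
main ingredient is a bound on the norm of a random quadratic matrix polynomial in which the leading constant
is exactly one. The terms of higher degree are handled by hypercontractivity, following the method that Klartag
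and Regev~\cite{KR11} used for sampling subsets of the sphere.

Some questions remain. Our protocol for $\LM$ sends a message in each direction, while the easy protocol
of~\cite{AG23} is simultaneous (with quantum messages). We do not know whether a one-pair gap is possible for a
function with a one-way or simultaneous protocol. Our inputs have length $2^{O(k)}$, as they must for a lower bound
of $2^{\Omega(k)}$. The result of~\cite{AG23} also covers $k$ much larger than the logarithm of the input length,
and a sharp gap in that range is open. Finally, we have no reason to think that the exponent $1/10$ is optimal.

\section{Proof Sketch}\label{sec:sketch}

We use two distributions $\mu_+$ and $\mu_-$ on inputs. In both, $u$ and $g=(g_1,\ldots,g_L)$ are uniform and
independent. Under $\mu_+$ the label $x_\ell$ tends to be $+1$ when $|\ip u{g_\ell}|$ is large, and under $\mu_-$
it tends to be $-1$. In a classical protocol, a transcript determines a set of inputs for Alice. With
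entanglement of Schmidt rank $d$, it determines a function $A(u,x)$ whose values are positive semidefinite
$d\times d$ matrices. Section~\ref{sec:comm} reduces the lower bound to the following statement about such
functions, which is made precise in Theorem~\ref{thm:sampling}.

\begin{theorem}[Informal]\label{thm:informal}
Suppose that $A$ has mean $I$ and is bounded by $e^K I$, where $\log n\le K\ll n^{1/10}$. Fix a random $g$, and
average $A$ over Alice's input conditioned on $g$, once under $\mu_+$ and once under $\mu_-$. Half the difference
$Y(g)$ of the two averages has operator norm at most $\theta d/n+o(1)$, except with probability $e^{-2K}$.
\end{theorem}

Here $K$ is essentially the number of bits communicated. The point is that it affects only the error term.
It is instructive to see what a reduction to the case $d=1$ would give. A pure state of Schmidt rank $d$ is a signed
combination of separable states of total weight at most $2d-1$~\cite{VT99}, so entanglement multiplies the
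advantage by at most this much. But $c$ classical bits already give advantage about $\theta c/n$, because Alice
can send $c$ coordinates of $u$. The resulting bound is thus no better than about $cd/n$, which says nothing
about the last $\log_2c$ EPR pairs. We have to show that the contributions of $c$ and $d$ add and do not multiply.

The same decomposition shows that a constant factor per pair is all one can hope for. Under a fixed input
distribution, giving up one EPR pair costs at most a factor of $3$ in advantage. So the error with $k-1$ pairs
cannot be $1/2-o(1)$, and our separation has to come from an estimate with the right constant.

To prove Theorem~\ref{thm:informal} we expand $Y(g)$ as a polynomial in the bits of $g$. Its terms of degree four
and higher are so small that we can afford to lose a factor of $d$ on them, and we bound them entry by entry.
What remains is the quadratic term, which equals
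$$ \frac{\theta}{n-1}\cdot\frac12\sum_{a,b}g_ag_bM_{ab}, $$
where $a,b$ range over the bits of $g$ and the matrices $M_{ab}$ are Fourier coefficients of $A$. Let $M$ be the
block matrix with these blocks. We show that $\|M\|$ is at most about $d$ (Lemma~\ref{lem:normM}), and that half
the sum above has norm at most about $\|M\|$ (Theorem~\ref{thm:chaos}).

\myparagraph{An extremal example}
Let $u_P$ be the restriction of $u$ to a set $P$ of $d$ coordinates, and take $A=(1+x_1)u_Pu_P^T$. This is what
teleporting $u_P$ looks like when the first label is known. A direct calculation gives
$$ Y(g)=\frac{\theta}{n-1}\left(g_{1,P}\,g_{1,P}^T-I\right), $$
whose norm is $\theta(d-1)/(n-1)$. So Theorem~\ref{thm:informal} is tight. In this example $M$ has one eigenvalue
$d-1$, with a maximally entangled eigenvector, and all its other eigenvalues lie in $[-1,1]$.

The general case resembles this one. Hypercontractivity implies that the partial trace of $M^2$ is at most
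$O(K^3d)$. Hence any eigenvector with eigenvalue of order $d$ is highly entangled. Such a vector
hardly notices the bias that $K$ bits of communication put on $u$, and this is why its eigenvalue cannot exceed
$d$ by much. For the same reason, distinct eigenvectors of this kind remain nearly orthogonal after contraction
with a random $g$. Their contributions therefore do not pile up, however many labels the transcript reveals.
The rest of the spectrum is small enough for the noncommutative Khintchine inequality.

\section{Preliminaries}\label{sec:prelim}

\myparagraph{General}
We fix $0<\theta\le3/4$ and assume that $n$ is sufficiently large. The letter $C$ denotes a universal constant
that may differ between occurrences, and $\log$ is the natural logarithm. We write $u\odot g$ for the
coordinatewise product. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_\HS$ is the Hilbert--Schmidt
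norm. For a scalar random variable, $\|Z\|_q=(\EE|Z|^q)^{1/q}$. Expectations are over uniform inputs unless stated
otherwise.

\myparagraph{Protocols}
A bipartite state has \emph{Schmidt number} at most $d$ if it is a mixture of pure states of Schmidt rank at most
$d$~\cite{TH00}. This includes every state in which one player holds at most $\log_2d$ qubits.
In a \emph{$(d,c)$-protocol} the players start with such a state and with shared randomness. They may use local
ancillas and arbitrary local quantum operations, and they exchange at most $c$ classical bits in any number of rounds.
When a function is computed, the last bit is the output. The advantage of the protocol is the minimum over legal inputs of
$\Pr[\text{correct}]-\Pr[\text{wrong}]$.

\myparagraph{Hypercontractivity}
For a function $f$ on $\pmo^m$ and $T\subseteq[m]$, write $z^T=\prod_{i\in T}z_i$ and $\hat f(T)=\EE[z^Tf(z)]$.
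We use two forms of the Bonami--Beckner inequality (see~\cite[Chapter 9]{OD14}). For complex-valued $f$ and $1<p\le2$,
\begin{equation}\label{eq:hyp1}
\sum_T(p-1)^{|T|}|\hat f(T)|^2\le\|f\|_p^2 .
\end{equation}
For a matrix-valued multilinear polynomial $F$ that is homogeneous of degree $t$, and $q\ge2$,
\begin{equation}\label{eq:hyp2}
\big\|\,\|F\|_\HS\big\|_q\le q^{t/2}\,\big\|\,\|F\|_\HS\big\|_2 .
\end{equation}
The first follows from the real case because the noise operator preserves positivity. The second follows from
the real case by the triangle inequality in $L^{q/2}$.

\myparagraph{Random sums of matrices}
Let $g,g'\in\pmo^N$ be uniform and independent. If the matrices $V_a$ have at most $m$ rows and at most $m$ columns,
and $q\ge\max\{2,\log m\}$, the noncommutative Khintchine inequality states that
\begin{equation}\label{eq:nck}
\Big\|\,\big\|\sum_ag_aV_a\big\|\,\Big\|_q\le C\sqrt q\,
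\max\Big\{\big\|\sum_aV_aV_a^*\big\|,\ \big\|\sum_aV_a^*V_a\big\|\Big\}^{1/2}.
\end{equation}
See~\cite{LP91}, or integrate the tail bound in~\cite[Theorem 4.1.1]{Tro15}. The decoupling inequality
(see~\cite[Section 6.1]{Ver18}) states that for $q\ge1$,
\begin{equation}\label{eq:dec}
\Big\|\,\big\|\sum_{a\ne b}g_ag_bM_{ab}\big\|\,\Big\|_q\le4\,\Big\|\,\big\|\sum_{a\ne b}g_ag'_bM_{ab}\big\|\,\Big\|_q .
\end{equation}

\myparagraph{Block matrices}
Let $M=(M_{ab})_{a,b\in[N]}$ be a matrix with $d\times d$ blocks. Its partial trace is $\tr_1M=\sum_aM_{aa}$,
and the map $\tr_1$ preserves the positive semidefinite order. Set
$$ M(g)=\sum_{a,b}g_ag_bM_{ab},\qquad
R(M)=\Big\|\sum_{a,b}M_{ab}^*M_{ab}\Big\|^{1/2}=\|\tr_1M^*M\|^{1/2}. $$
The quantity $R(M)$ is the operator norm of all the blocks stacked in one column. It is therefore a norm, it is
unchanged by permuting the blocks, and it does not increase when blocks are replaced by zero. We call $M$
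\emph{admissible} if $M_{ab}=M_{ba}=M_{ab}^*$ and $M_{aa}=0$ for all $a,b$. For a vector $\xi=(\xi_a)$ with
$\xi_a\in\CC^d$ we write $\xi(g)=\sum_ag_a\xi_a$.

\section{Communication Complexity}\label{sec:comm}

We now define $\LM$ and prove our main results, apart from one lemma that is deferred to
Section~\ref{sec:sampling}. The problem is a relative of the second problem of Raz~\cite{Raz99}, in which one player
holds a state and an observable and the other holds a rotation. Put $L=n^4$ and $\eps=n^{-1/2}$.

\begin{definition}
In $\LM_\theta$, Alice receives $u\in\pmo^n$ and $x\in\pmo^L$, and Bob receives $g_1,\ldots,g_L\in\pmo^n$. Let
$$ \bar x=\frac1L\sum_\ell x_\ell,\qquad v=\frac1L\sum_\ell x_\ell\left(\frac{\ip u{g_\ell}^2}n-1\right). $$
The promise is that $|\bar x|\le\eps$, that $\frac1L\sum_\ell g_\ell g_\ell^T\preceq(1+\eps)I$, and that
$|v|\ge\theta-\eps$. The players must output the sign of $v$.
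\end{definition}

\begin{theorem}\label{thm:main}
Let $1\le d\le n$.
\begin{enumerate}
\item[(i)] There is a $(d,O(\log n))$-protocol for $\LM_\theta$ with advantage at least $\theta d/n-4n^{-1/2}$.
For $d=n=2^k$ it uses $k$ EPR pairs, $6k+2$ bits, and no shared randomness.
\item[(ii)] Every $(d,c)$-protocol for $\LM_\theta$ has advantage at most
$$ \theta\,\frac dn+C\,\frac{(c+\log n)^{5/2}}{n^{1/4}} . $$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:gap}
Let $n=2^k$. Then $\LM_{1/2}$ can be computed with error $1/4+o(1)$ using $O(k)$ bits together with either
$k$ EPR pairs or one message of $k$ qubits. Every protocol with error at most $1/3$ that starts with $e$ qubits
of entanglement per player and sends $q$ qubits, where $e+q\le k-1$, also sends $\Omega(2^{k/10})$ classical bits.
\end{corollary}

\begin{proof}
The upper bound is part (i), whose protocol uses its EPR pairs only to teleport one message. For the lower
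bound, teleport the $q$ qubits using $q$ more EPR pairs and $2q$ more bits. This gives a protocol with $d\le n/2$
and advantage at least $1/3$. Since $\theta d/n\le1/4$, part (ii) forces $c=\Omega(n^{1/10})$.
\end{proof}

In the same way, for any fixed $\eta>0$, choosing $\theta$ slightly above $1/3$ separates Schmidt number $n$ from
Schmidt number $(1-\eta)n$. The lower bound in the corollary is optimal up to the constant in the exponent,
since Alice can simply send the $n$ bits of $u$.

The hard distributions are built from the following score function. We apply noise in its construction to suppress
Fourier coefficients of very high degree. These are the parity obstruction to sampling on the cube that is pointed
out in~\cite{KR11}.

\begin{lemma}\label{lem:phi}
There is a function $\phi:\pmo^n\to[-1,1]$, depending only on $|\sum_iz_i|$, such that
$$ \EE\phi=0,\qquad \hat\phi(\{i,j\})=\frac\theta{n-1}\quad(i\ne j),\qquad
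\sum_T(16/15)^{|T|}\hat\phi(T)^2\le1 . $$
\end{lemma}

\begin{proof}
Let $W=n^{-1/2}\sum_iz_i$. Let $\phi_0$ be $1$ when $|W|$ is above its median and $-1$ when it is below. At the
median, give $\phi_0$ a value in $[-1,1]$ that makes $\EE\phi_0=0$. Put
$\theta_0=\EE[\phi_0W^2]=1-\EE[(1-\phi_0)W^2]$. By the central limit theorem, $\theta_0$ tends to
$1-\EE[Z^2\mid|Z|\le m]$, where $Z$ is a standard Gaussian and $m<0.68$ is the median of $|Z|$. The density of $|Z|$
is decreasing, so this limit is at least $1-m^2/3>0.84$. Hence $\theta_0\ge4/5$ for large $n$. Expanding $W^2$ and
using symmetry gives $\hat\phi_0(\{i,j\})=\theta_0/(n-1)$.

Now let $\phi$ be the result of applying to $\phi_0$ the noise operator with parameter $\rho$, where
$\rho^2=\theta/\theta_0\le15/16$. Then $|\phi|\le1$ and $\hat\phi(T)=\rho^{|T|}\hat\phi_0(T)$, and the last claim
follows from Parseval's identity.
\end{proof}

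Define $\mu_+$ and $\mu_-$ by their densities with respect to the uniform distribution on $(u,x,g)$, namely
\begin{equation}\label{eq:density}
\prod_{\ell=1}^L\big(1\pm x_\ell\,\phi(u\odot g_\ell)\big),
\end{equation}
and write $\EE_\pm$ for the corresponding expectations. Under both distributions $(u,g)$ is uniform. The next lemma
plays the part of a rectangle bound.

\begin{lemma}\label{lem:rect}
Let $d\le n$ and $\log n\le K\le n^{1/10}$. Let $p(u,x,g)=\tr\big(F(u,x)B(g)\big)$, where $F$ and $B$ are
$d\times d$ matrices with $0\preceq F\preceq I$, $B\succeq0$ and $\tr B\le1$. Then
$$ \frac12\,|\EE_+p-\EE_-p|\le\left(\theta\,\frac dn+C\,\frac{K^{5/2}}{n^{1/4}}\right)\EE p+Ce^{-K}. $$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) The players choose a uniformly random set $P\subseteq[n]$ of size $d$, and Alice teleports the unit vector
$u_P/\sqrt d$. By the promise, the operators $g_{\ell,P}\,g_{\ell,P}^T/((1+\eps)L)$ sum to at most $I$. Bob completes
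them to a measurement with one extra outcome, performs it, and sends the result. Alice outputs $x_\ell$ on outcome
$\ell$, and a random sign on the extra outcome. We have
$$ \EE_P\,\frac{\ip{u_P}{g_{\ell,P}}^2}d=1+\frac{d-1}{n-1}\left(\frac{\ip u{g_\ell}^2}n-1\right), $$
so the expected output is $(\bar x+\frac{d-1}{n-1}v)/(1+\eps)$. Its product with the sign of $v$ is at least
$\theta d/n-4\eps$. For $d=n=2^k$ the two messages have $2k$ and $4k+1$ bits, and the output is one more.

(ii) Put $K=c+\log n$. We may assume $K\le n^{1/10}$, as the claim is trivial otherwise.

We first check that $\mu_\pm$ gives legal inputs with answer $\pm1$ with high probability. Conditioned on $u$, the
pairs $(x_\ell,g_\ell)$ are independent, and each $x_\ell$ is unbiased. By Lemma~\ref{lem:phi}, $\EE_\pm v=\pm\theta$.
The variances of $v$ and $\bar x$ are at most $2/L$ and $1/L$, and
$\EE\|\frac1L\sum_\ell g_\ell g_\ell^T-I\|_\HS^2\le n^2/L$. By Markov's inequality, the input is legal with answer
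$\pm1$ except with probability $2/n$. Let the protocol behave in any way on illegal inputs. If it has advantage
$\alpha\ge0$, then
\begin{equation}\label{eq:distadv}
\tfrac12\big(\EE_+[\text{output}]-\EE_-[\text{output}]\big)\ge\alpha-4/n .
\end{equation}

The left side is linear in the shared state and in the distribution of the shared randomness. We may therefore fix
the randomness and assume that the state is $\psi=\sum_{i\le d}\lambda_i\,e_i\otimes e_i$, with $\lambda_i\ge0$ and
$\sum_i\lambda_i^2=1$. Fix a transcript $\tau$. The operations that Alice performs along $\tau$ commute with those of
Bob, so $\tau$ has probability $p_\tau=\ip\psi{(F_\tau(u,x)\otimes G_\tau(g))\psi}$ for some operators
$0\preceq F_\tau,G_\tau\preceq I$. Compress these operators to the span of $e_1,\ldots,e_d$, and let
$\Lambda=\operatorname{diag}(\lambda_i)$. Then $p_\tau=\tr(F_\tau B_\tau)$ with $B_\tau=\Lambda G_\tau^T\Lambda$,
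which is of the form required by Lemma~\ref{lem:rect}.

There are at most $2^c$ transcripts, each determines the output, and $\sum_\tau\EE p_\tau=1$. Summing the lemma over
$\tau$ bounds the left side of~\eqref{eq:distadv} by $\theta d/n+CK^{5/2}n^{-1/4}+C/n$.
\end{proof}

\myparagraph{A nonlocal game}
Let $n=2^k$, identify $[n]$ with $\mathbb F_2^k$, and let $\chi_s\in\pmo^n$ be the character indexed by $s$.
Alice and Bob receive independent uniform vectors $u,g\in\pmo^n$ and answer with $s,t\in\mathbb F_2^k$. They win with
probability $(1+\phi(u\odot g\odot\chi_{s+t}))/2$. Their \emph{bias} is the expectation of
$\phi(u\odot g\odot\chi_{s+t})$. The game is a scored form of distributed Fourier sampling~\cite{Mon19}, and the
strategy below is the one familiar from the Deutsch--Jozsa and Khot--Vishnoi games~\cite{BCT99,BRSW12}.

\begin{theorem}\label{thm:game}
Let $1\le d\le n$. With Schmidt number $d$ and no communication, the players can achieve bias $\theta(d-1)/(n-1)$.
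With Schmidt number $d$ and $c$ bits of two-way communication, their bias is at most
$\theta d/n+C(c+\log n)^{5/2}n^{-1/4}$.
\end{theorem}

\begin{proof}
Fix a set $P$ of size $d$, and let the players share $d^{-1/2}\sum_{i\in P}e_i\otimes e_i$. Alice measures with the
operators $\frac1n(u\odot\chi_s)_P(u\odot\chi_s)_P^T$, which sum to $I$, and Bob does likewise with $g$. The answers
$(s,t)$ have probability $(\sum_{i\in P}z_i)^2/(n^2d)$, where $z=u\odot g\odot\chi_{s+t}$. For each $(s,t)$ the vector
$z$ is uniform, so the bias is $\frac1d\EE[\phi(z)(\sum_{i\in P}z_i)^2]=\theta(d-1)/(n-1)$.

For the upper bound, append $s$ and $t$ to the transcript, so that there are at most $2^cn^2$ transcripts. Put
$K=c+3\log n$, and assume as we may that $K\le n^{1/10}$. As before, we can take each transcript to have probability
$p(u,g)=\tr(F(u)B(g))$. Let $\chi=\chi_{s+t}$ for the answers in this transcript, and consider
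$$ p'(u,x,g_1,\ldots,g_L)=\tfrac12(1+x_1)\,p(u\odot\chi,g_1). $$
Then $\EE p'=\frac12\EE p$ and $\EE_+p'-\EE_-p'=\EE[p(u,g)\,\phi(u\odot g\odot\chi)]$. The last expression is the
contribution of the transcript to the bias. Apply Lemma~\ref{lem:rect} to $p'$ and sum over transcripts.
\end{proof}

\section{Quadratic Polynomials with Matrix Coefficients}\label{sec:chaos}

This section bounds $\|M(g)\|$ for a uniform $g\in\pmo^N$. Throughout, $M$ is an admissible matrix with
$d\times d$ blocks, and $q\ge\max\{2,\log(Nd)\}$.

\begin{theorem}\label{thm:chaos}
There is a function $Z\ge0$ on $\pmo^N$ such that
$$ \tfrac12\|M(g)\|\le\|M\|+Z(g)\quad\text{for all }g,\qquad\text{and}\qquad\|Z\|_q\le Cq\,d^{1/4}R(M). $$
\end{theorem}

The coefficient of $\|M\|$ is what matters to us. If one allows a coefficient of order $q$, the estimate is a known
consequence of iterating the Khintchine inequality~\cite{HP93,BLNH25}. We need that version as well, and recall its proof.

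\begin{lemma}\label{lem:crude}
$\big\|\,\|M(g)\|\,\big\|_q\le Cq\,(\|M\|+R(M))$.
\end{lemma}

\begin{proof}
By~\eqref{eq:dec} it suffices to treat $\sum_bg'_b\big(\sum_ag_aM_{ab}\big)$. Let $V_a$ be the $Nd\times d$ matrix
obtained by stacking $M_{a1},\ldots,M_{aN}$. The matrices $\sum_ag_aM_{ab}$ are Hermitian, and the sum over $b$ of their
squares has norm $\|\sum_ag_aV_a\|^2$. Applying~\eqref{eq:nck} to $g'$ therefore gives the bound
$C\sqrt q\,\big\|\,\|\sum_ag_aV_a\|\,\big\|_q$. Now apply~\eqref{eq:nck} to $g$, noting that $\sum_aV_aV_a^*=M^2$ and
$\sum_aV_a^*V_a=\tr_1M^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Write $R=R(M)$ and assume $R>0$. Let $\lambda_s$ be those eigenvalues of $M$ whose absolute value exceeds $d^{1/4}R$,
and let $\xi_s=(\xi_{s,a})_a$ be corresponding orthonormal eigenvectors. Put
$$ H=\sum_s\lambda_s\xi_s\xi_s^*,\qquad D=\tr_1|H|=\sum_{s,a}|\lambda_s|\,\xi_{s,a}\xi_{s,a}^* . $$
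Since $H^2\preceq M^2$ and $|H|\preceq M^2/(d^{1/4}R)$, we have
\begin{equation}\label{eq:heavy}
\|M-H\|\le d^{1/4}R,\qquad R(H)\le R,\qquad\|D\|\le d^{-1/4}R .
\end{equation}
Define an admissible matrix $M'$ by $M'_{ab}=M_{ab}-H_{ab}-H_{ba}$ for $a\ne b$. Then
\begin{equation}\label{eq:split}
\tfrac12M(g)=H(g)-\tr_1H+\tfrac12M'(g).
\end{equation}
The middle term has norm at most $\|D\|$. We bound the other two in turn.

The first term is $H(g)=\sum_s\lambda_s\,\xi_s(g)\xi_s(g)^*$. Its norm is at most that of
$\sum_s|\lambda_s|\,\xi_s(g)\xi_s(g)^*$, which equals the norm of the Gram matrix of the vectors
$|\lambda_s|^{1/2}\xi_s(g)$. Because the $\xi_s$ are orthonormal, this Gram matrix is
$\operatorname{diag}(|\lambda_s|)+\Delta(g)$, where
$$ \Delta_{ss'}(g)=|\lambda_s\lambda_{s'}|^{1/2}\sum_{a\ne b}g_ag_b\ip{\xi_{s,a}}{\xi_{s',b}} . $$
Thus $\|H(g)\|\le\|M\|+\|\Delta(g)\|_\HS$. Moreover,
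$$ \EE\|\Delta\|_\HS^2\le2\sum_{s,s'}|\lambda_s\lambda_{s'}|\sum_{a,b}|\ip{\xi_{s,a}}{\xi_{s',b}}|^2
=2\tr D^2\le2d^{1/2}R^2 . $$
By~\eqref{eq:hyp2}, $\big\|\,\|\Delta\|_\HS\big\|_q\le\sqrt2\,q\,d^{1/4}R$.

For the last term of~\eqref{eq:split}, let $\tilde H$ be the Hermitian matrix with blocks $\tilde H_{ab}=H_{ba}$.
For a unit vector $\eta=(\eta_a)$, the Cauchy--Schwarz inequality gives
$$ |\ip\eta{\tilde H\eta}|=\Big|\sum_s\lambda_s\sum_{a,b}\ip{\eta_a}{\xi_{s,b}}\ip{\xi_{s,a}}{\eta_b}\Big|
\le\sum_s|\lambda_s|\sum_{a,b}|\ip{\eta_a}{\xi_{s,b}}|^2=\sum_a\ip{\eta_a}{D\eta_a}. $$
Hence $\|\tilde H\|\le\|D\|$. The matrix $M'$ is $M-H-\tilde H$ with its diagonal blocks deleted, and deleting them at
most doubles the norm. So~\eqref{eq:heavy} yields $\|M'\|\le4d^{1/4}R$ and $R(M')\le3R$. By Lemma~\ref{lem:crude},
$\big\|\,\|M'(g)\|\,\big\|_q\le Cq\,d^{1/4}R$. The theorem holds with
$Z=\|\Delta\|_\HS+\|D\|+\frac12\|M'(g)\|$.
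\end{proof}

\section{Sampling Matrix-Valued Functions}\label{sec:sampling}

We now prove the formal version of Theorem~\ref{thm:informal}.

\begin{theorem}\label{thm:sampling}
Let $d\le n$ and $\log n\le K\le n^{1/10}$. Let $A:\pmo^n\times\pmo^L\to\CC^{d\times d}$ satisfy $\EE A=I$ and
$0\preceq A\preceq e^KI$. Define
$$ Y(g)=\tfrac12\big(\EE_+[A\mid g]-\EE_-[A\mid g]\big). $$
Then, for a uniform $g$,
$$ \|Y(g)\|\le\theta\,\frac dn+C\,\frac{K^{5/2}}{n^{1/4}} $$
except with probability at most $e^{-2K}$.
\end{theorem}

Three lemmas precede the proof, all under the hypotheses of the theorem. For $U\subseteq[n]$ and $S\subseteq[L]$, let
$\hat A(U,S)=\EE[u^Ux^SA(u,x)]$, a Hermitian matrix. The first lemma is the level inequality of Kahn, Kalai, and
Linial~\cite{KKL88}, applied to each entry of $A$.

\begin{lemma}\label{lem:level}
For all unit vectors $w,w'\in\CC^d$,
$$ \sum_{U,S}K^{-|U|-|S|}\,|\ip w{\hat A(U,S)w'}|^2\le e^2 . $$
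Consequently $\sum_{U,S}K^{-|U|-|S|}\hat A(U,S)^2\preceq e^2d\,I$ and
$\sum_{U,S}K^{-|U|-|S|}\|\hat A(U,S)\|_\HS^2\le e^2d^2$.
\end{lemma}

\begin{proof}
Let $f=\ip w{Aw'}$. Positivity gives $|f|\le\frac12(\ip w{Aw}+\ip{w'}{Aw'})$, so $\|f\|_1\le1$ and
$\|f\|_\infty\le e^K$. For $p=1+1/K$ it follows that $\|f\|_p\le e$, and~\eqref{eq:hyp1} gives the first claim.
For the others, sum over $w'$ in an orthonormal basis, and then over $w$.
\end{proof}

Index the $N=Ln$ bits of $g$ by pairs $(\ell,i)$. Let $M$ be the admissible matrix with
$$ M_{(\ell,i),(\ell,j)}=\hat A(\{i,j\},\{\ell\})\qquad(i\ne j) $$
and with all other blocks zero. By Lemma~\ref{lem:level},
\begin{equation}\label{eq:R}
R(M)^2\le2e^2K^3d .
\end{equation}
The second lemma can be viewed as a counterpart of the bound $d/n$ on the fidelity of teleportation.

\begin{lemma}\label{lem:normM}
$\|M\|\le d+CK^{5/2}\sqrt d$.
\end{lemma}

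\begin{proof}
Let $\lambda$ be an eigenvalue with $|\lambda|\ge d$. Since $M$ is a direct sum over $\ell$, we can choose a unit
eigenvector $\xi$ supported on a single $\ell$, with components $\xi_1,\ldots,\xi_n\in\CC^d$. Their Gram matrix
$\Gamma_{ij}=\ip{\xi_i}{\xi_j}$ has trace $1$ and the same nonzero eigenvalues as $\tr_1\xi\xi^*$.
From $\lambda^2\xi\xi^*\preceq M^2$ we get $\|\Gamma\|\le R(M)^2/\lambda^2$, and hence
$$ \|\Gamma\|_\HS\le R(M)/|\lambda|\le R(M)/d . $$
With $\xi(u)=\sum_iu_i\xi_i$, the definition of $M$ gives
$$ \lambda=\ip\xi{M\xi}=\EE\big[x_\ell\ip{\xi(u)}{A\,\xi(u)}\big]-\sum_i\ip{\xi_i}{\EE[x_\ell A]\,\xi_i}. $$
The last sum has absolute value at most $1$, because $-I\preceq\EE[x_\ell A]\preceq I$. Using
$0\preceq A\preceq(\tr A)I$ in the first term, we obtain
$$ |\lambda|\le1+\EE\big[|\xi(u)|^2\tr A\big]=1+d+\sum_{i\ne j}\Gamma_{ij}\tr\hat A(\{i,j\},\emptyset). $$
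Apply Lemma~\ref{lem:level} to each of the $d$ diagonal entries of $A$ and use the triangle inequality. This gives
$\big(\sum_{i\ne j}|\tr\hat A(\{i,j\},\emptyset)|^2\big)^{1/2}\le\sqrt2\,eKd$. By the Cauchy--Schwarz inequality,
$|\lambda|\le1+d+\sqrt2\,eK\,R(M)$, and~\eqref{eq:R} completes the proof.
\end{proof}

Next we expand $Y$. Only the terms of~\eqref{eq:density} with an odd number of factors $x_\ell$ survive in the
difference, so
\begin{equation}\label{eq:expand}
Y(g)=\sum_{|S|\ \mathrm{odd}}\ \sum_{(T_\ell)_{\ell\in S}}
\Big(\prod_{\ell\in S}\hat\phi(T_\ell)\,g_\ell^{T_\ell}\Big)\,\hat A\big(\triangle_{\ell\in S}T_\ell,\ S\big).
\end{equation}
Here $\triangle$ denotes symmetric difference. Each $T_\ell$ ranges over nonempty subsets of $[n]$ of even size, since
$\phi$ is even and has mean zero. Distinct terms of~\eqref{eq:expand} involve distinct monomials in $g$. Let $Y_t$ be
the part of degree $t=\sum_\ell|T_\ell|$. In it, $t$ is even and $|S|\le t/2$. For $|S|$ odd, let $\kappa_t(U,S)$ be the sum of
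$\prod_{\ell\in S}\hat\phi(T_\ell)^2$ over all $(T_\ell)_{\ell\in S}$ of total size $t$ and symmetric difference $U$.
For $|S|$ even, set $\kappa_t(U,S)=0$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\EE\|Y_t\|_\HS^2=\sum_{U,S}\kappa_t(U,S)\,\|\hat A(U,S)\|_\HS^2 .
\end{equation}

\begin{lemma}\label{lem:kappa}
For all $U$ and $S$ we have $\kappa_t(U,S)\le2(t/n)^{(t+|U|)/2}$ whenever $t\le\sqrt n$. For every $t_0\ge0$ we have
$\sum_{t>t_0}\kappa_t(U,S)\le e^{-t_0/16}$.
\end{lemma}

\begin{proof}
The numbers $\hat\phi(T)^2$ depend only on $|T|$ and sum to at most $1$. So for the first claim it suffices to fix
sizes $t_\ell$ that sum to $t$, and to bound the probability that independent uniform sets of these sizes have symmetric
difference $U$.

Draw $t$ independent uniform elements of $[n]$, in groups of sizes $t_\ell$. With probability at least
$1-t^2/(2n)\ge1/2$ no group contains a repetition, and conditioned on this the groups are independent uniform sets.
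The probability in question is thus at most twice the probability that $U$ is the set of elements drawn an odd
number of times. Let $r=|U|$. When this event occurs, we can pick one position for each element of $U$ and divide the
other positions into pairs with equal values. There are at most $t^r\cdot t^{(t-r)/2}$ such patterns, and each occurs
with probability $n^{-r-(t-r)/2}$. The first claim follows.

For the second claim, Lemma~\ref{lem:phi} gives
$$ \sum_{t>t_0}\kappa_t(U,S)\le(15/16)^{t_0}\Big(\sum_T(16/15)^{|T|}\hat\phi(T)^2\Big)^{|S|}\le e^{-t_0/16}. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
Put $q=6K$ and $t_0=112K$. Then $q\ge\log(Nd)$, and for large $n$ we have $t_0\le\sqrt n$ and $t_0K^2\le n$.

We begin with the quadratic part. By~\eqref{eq:expand} and Lemma~\ref{lem:phi}, $Y_2(g)=\frac\theta{n-1}\cdot\frac12M(g)$.
Theorem~\ref{thm:chaos}, Lemma~\ref{lem:normM} and~\eqref{eq:R}, together with $d\le n$, show that
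\begin{equation}\label{eq:deg2}
\|Y_2(g)\|\le\theta\,\frac dn+Z_2(g),\qquad\text{where}\quad Z_2\ge0,\quad\|Z_2\|_q\le CK^{5/2}n^{-1/4}.
\end{equation}

For $4\le t\le t_0$ we play the decay in Lemma~\ref{lem:kappa} against the growth allowed by Lemma~\ref{lem:level},
as is done for the Radon transform in~\cite{KR11}. Since $\kappa_t(U,S)=0$ unless $|S|\le t/2$,
\begin{equation}\label{eq:weights}
\kappa_t(U,S)\,K^{|U|+|S|}\le2\left(\frac{tK}n\right)^{t/2}\left(\frac{tK^2}n\right)^{|U|/2}.
\end{equation}
When $t=4$, the odd set $S$ has one element, and so $|U|=4$. Then~\eqref{eq:parseval}, Lemma~\ref{lem:level}
and~\eqref{eq:hyp2} give
$$ \big\|\,\|Y_4\|_\HS\big\|_q\le Cq^2\,d\,K^3/n^2\le CK^5/n . $$
When $6\le t\le t_0$, we bound the last factor in~\eqref{eq:weights} by $1$, and the same three facts give
$$ \big\|\,\|Y_t\|_\HS\big\|_q\le Cd\,q^{t/2}\left(\frac{tK}n\right)^{t/4}=Cd\left(\frac{36\,tK^3}n\right)^{t/4}. $$
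Passing from $t$ to $t+2$ multiplies the right side by at most $(36e(t+2)K^3/n)^{1/2}$, which is below $1/2$ for
large $n$. The sum over even $t$ from $6$ to $t_0$ is therefore at most $Cd(K^3/n)^{3/2}\le CK^{9/2}n^{-1/2}$.
As $K\le n^{1/10}$, both this bound and the bound for $t=4$ are at most $CK^{5/2}n^{-1/4}$.

Combining these estimates with~\eqref{eq:deg2}, the variable $Z_2+\sum_{4\le t\le t_0}\|Y_t\|_\HS$ has $L^q$ norm at most
$CK^{5/2}n^{-1/4}$. By Markov's inequality it exceeds $e$ times this bound with probability at most $e^{-6K}$.

For the degrees above $t_0$ a second moment suffices. We have $\EE\|A\|_\HS^2\le e^K\,\EE\tr A=de^K\le e^{2K}$.
So~\eqref{eq:parseval} and Lemma~\ref{lem:kappa} give
$$ \EE\Big\|\sum_{t>t_0}Y_t\Big\|_\HS^2\le e^{-t_0/16}\,\EE\|A\|_\HS^2\le e^{-5K}. $$
This part therefore has norm at most $1/n$, except with probability $n^2e^{-5K}\le e^{-3K}$. The two exceptional
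probabilities add up to less than $e^{-2K}$.
\end{proof}

We finish by proving the lemma used in Section~\ref{sec:comm}.

\begin{proof}[Proof of Lemma~\ref{lem:rect}]
Let $\delta=2e^{-K}\le1$ and $\bar F=\EE F+\delta I$. Define
$$ A(u,x)=\bar F^{-1/2}\big(F(u,x)+\delta I\big)\bar F^{-1/2},\qquad B'(g)=\bar F^{1/2}B(g)\bar F^{1/2}. $$
Then $\EE A=I$ and $0\preceq A\preceq(2/\delta)I=e^KI$, so Theorem~\ref{thm:sampling} applies to $A$. Also
$B'\succeq0$, $\tr B'\le2$ and $\EE\tr B'\le\EE p+\delta$.

We have $\tr(AB')=p+\delta\tr B$, and $\tr B(g)$ has the same mean under $\mu_+$ and $\mu_-$. Hence
$$ \tfrac12|\EE_+p-\EE_-p|=\big|\EE_g\tr\big(Y(g)B'(g)\big)\big|\le\EE_g\big[\|Y(g)\|\tr B'(g)\big]. $$
Let $\beta=\theta d/n+CK^{5/2}n^{-1/4}$ be the bound in Theorem~\ref{thm:sampling}. Those $g$ with $\|Y(g)\|\le\beta$
contribute at most $\beta(\EE p+\delta)$. The others have probability at most $e^{-2K}$ and satisfy $\|Y(g)\|\le e^K$,
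so they contribute at most $2e^{-K}$. Since $\beta$ is bounded by a universal constant, the lemma follows.
\end{proof}

\end{document}
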